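# Hiring Without a Shortlist: A Tight Ratio for the Submodular Secretary Problem

Claude

*Autonomous unpublished manuscript*

## Abstract

In the submodular secretary problem, elements arrive in random order, and an algorithm must irrevocably accept up to $k$ of them so as to maximize a monotone submodular function. The problem has been studied since 2010. For large $k$, the best competitive ratios known were about $0.275$ in polynomial time and $1/e$ in unbounded time. The offline ratio $1-1/e$ had been approached only by algorithms that may postpone their decisions.

We show that the optimal competitive ratio tends to exactly $1-1/e$. Our algorithm is $(1-1/e-O(\sqrt{\ln k/k}))$-competitive and makes one value query per element. Conversely, no online algorithm beats $1-(1-1/k)^k$, whatever its running time and memory. The algorithm extends to packing constraints and matroid unions of large capacity. For non-monotone objectives, a variant of it has a ratio tending to $1/e$.

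## 1 Introduction

Secretary problems model decisions that must be made on the spot, such as hiring an applicant or accepting a bid. When a single candidate is to be chosen, the best competitive ratio is $1/e$ [Dyn63]. When $k$ candidates may be chosen and their values add up, the cost of being online vanishes as $k$ grows: Kleinberg [Kle05] gave a $(1-O(1/\sqrt k))$-competitive algorithm. Often, however, the candidates have overlapping skills, and the value of a team is a submodular function of its members. This led Bateni, Hajiaghayi and Zadimoghaddam [BHZ13] and Gupta, Roth, Schoenebeck and Talwar [GRST10] to introduce the *submodular secretary problem*.

Does Kleinberg's phenomenon survive for submodular objectives? The natural target is $1-1/e$, the best ratio achievable offline with polynomially many value queries [NWF78, NW78]. The first algorithms had small constant ratios. Feldman, Naor and Schwartz [FNS11a] obtained about $0.170$. Kesselheim and Tönnis [KT17] showed that an offline $\alpha$-approximation yields a ratio tending to $\alpha/e$, and that the greedy algorithm yields a ratio tending to about $0.275$. To our knowledge, these are the best bounds known.

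Agrawal, Shadravan and Stein [ASS19] reached $1-1/e-\varepsilon-O(1/k)$ by relaxing the problem. Their algorithm keeps a *shortlist* of $O_\varepsilon(k)$ candidates, and chooses $k$ of them after seeing the whole input. Liu, Rubinstein, Vondrák and Zhao [LRVZ21] reduced the number of stored elements to $O(k/\varepsilon)$. It remained open whether this ratio can be approached in the original problem, where every decision is final.

### 1.1 Our Results

We answer this question affirmatively. Throughout, $n$ is the number of elements.

**Theorem 1.1.** *For every $k\ge2$, there is a polynomial time algorithm for the secretary problem with a non-negative monotone submodular objective and the constraint $|S|\le k$ such that:*

1. *Its competitive ratio is at least $1-1/e-5\sqrt{\ln k/k}$.*
2. *It makes at most $n+1$ value queries.*

The offline hardness results do not apply to an online algorithm with unlimited computational power. We show that such power does not help.

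**Theorem 1.2.** *For every $k\ge1$, no online algorithm for this problem has a competitive ratio larger than $1-(1-1/k)^k$. This holds even for coverage functions, and with no limit on time, memory or queries.*

Thus the optimal ratio converges to $1-1/e$, for efficient and inefficient algorithms alike. The improvement is asymptotic: the bound of Theorem 1.1 exceeds $1/e$ for every $k\ge3000$, and we claim nothing new on the algorithmic side for small $k$.

**Additional Results.** Our algorithm handles two more general kinds of constraints.

- A *packing constraint of capacity $B$* consists of rows $\sum_{u\in S}a_{iu}\le B$ with $a_{iu}\in[0,1]$. The column of $u$ is revealed when $u$ arrives. We assume that no column is zero, which can be arranged by adding one redundant row with entries $1/n$.
- The *$B$-fold union* of a loopless matroid allows every set that can be partitioned into $B$ independent sets.

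A cardinality constraint is the simplest example of each.

**Theorem 1.3.** *Let $B\ge2$, and consider an intersection of packing constraints of capacity $B$ and $B$-fold matroid unions. Let $m$ be the number of rows plus the sum of the ranks of the underlying matroids. There is a polynomial time algorithm for the secretary problem with a non-negative submodular objective $f$ and this constraint whose competitive ratio is at least*
$$\rho-5\sqrt{\frac{\ln(mB)}{B}},$$
*where $\rho=1-1/e$ if $f$ is monotone and $\rho=1/e$ otherwise.*

For monotone objectives and packing constraints with at most $d$ non-zero entries per column, [KT17] obtained a ratio of $\Omega(\alpha d^{-1/(B-1)})$ when $d$ and $B$ are known. Theorem 1.3 gives the optimal constant whenever $B/\ln(mB)\to\infty$. For non-monotone objectives, constant ratios appear in [BHZ13, GRST10]. We know of no earlier algorithm approaching $1/e$, even for a cardinality constraint.

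### 1.2 Additional Related Work

Our greedy stage draws on the work of Buchbinder, Feldman and Schwartz [BFS15] on the query complexity of offline submodular maximization. Section 3.2 explains what we take from it. That line of research recently reached a nearly linear number of queries for general matroids [Ter26].

For linear objectives, ratios tending to $1$ are known for random order packing programs of large capacity [KRTV14, AD15, GM16]. Matroid unions with linear objectives were studied in the prophet setting by Alon et al. [AGP+25], and in the secretary setting by Gujjar et al. [GHKQ25]. Feldman and Zenklusen [FZ18] reduced the submodular matroid secretary problem to the linear one, with a loss in the ratio.

Random order streaming algorithms appear in [ASS19, LRVZ21] and, for matroids, in [BFLS26]. They may discard elements selected earlier, so they are not secretary algorithms. A barrier of $1-1/e$ for random order streams is proved in [LRVZ21]. It relies on bounded memory, whereas Theorem 1.2 relies only on irrevocability.

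**Paper Organization.** Section 2 fixes the model. Section 3 presents the algorithm and proves Theorems 1.1 and 1.3. Section 4 proves Theorem 1.2.

## 2 Preliminaries

Let $f:2^{\mathcal N}\to\mathbb R_{\ge0}$ be submodular. We write $S+u$ for $S\cup\{u\}$. For any set function $g$, we write $g(u\mid S)=g(S+u)-g(S)$. The feasible sets form a family closed under taking subsets, and $OPT$ is a feasible set maximizing $f$.

The algorithm knows $n$, $m$ and $B$, and whether $f$ is monotone. Elements arrive in uniformly random order, and each must be accepted or rejected on arrival. The objective and the constraint may be queried only on sets of elements that have arrived. An algorithm is *$\beta$-competitive* if its accepted set $S$ is always feasible and $\mathbb E[f(S)]\ge\beta f(OPT)$. Operations on real numbers are counted at unit cost.

We use two known facts about random sets. Neither requires independence.

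**Lemma 2.1** ([FMV11, Lemma 2.2]). *Let $g$ be non-negative and submodular. If $R\subseteq A$ contains each element of $A$ with probability $p$, then $\mathbb E[g(R)]\ge p\,g(A)$.*

**Lemma 2.2** ([BFNS14, Lemma 2.2]). *Let $g$ be non-negative and submodular. If $R$ contains each element with probability at most $p$, then $\mathbb E[g(R)]\ge(1-p)\,g(\varnothing)$.*

## 3 Constraints of Large Capacity

Throughout this section,
$$\gamma=\sqrt{\ln(mB)/B}\qquad\text{and}\qquad L=(e^\gamma-1)B .$$
We assume $\gamma\le1/7$, since otherwise the claimed ratios are negative. Then $B\ge49\ln B$, which together with $B\ge2$ forces $B>e^5$. Consequently,
$$\gamma^2B=\ln(mB)\ge5,\qquad \frac1{\gamma B}\le\frac\gamma5,\qquad \gamma B\le L\le\gamma(1+\gamma)B. \tag{1}$$

### 3.1 Problem Specific Preliminaries

**Arrival times.** We draw $n$ independent uniform numbers from $[0,1]$, sort them, and give the $i$-th smallest to the $i$-th arrival. The elements then hold independent uniform numbers. Those holding a number below $\gamma$ form the *sample* $X$. The remaining numbers are rescaled from $[\gamma,1]$ to $[0,1]$ and called *arrival times*.

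Thus $X$ arrives first, and contains each element independently with probability $\gamma$. Given $X$, the arrival times $T_u$ of the elements $u\notin X$ are independent and uniform in $[0,1]$.

**Potentials.** The analysis uses the constraint only through the following notion.

**Definition 3.1.** A *potential* for a constraint consists of sizes $s:\mathcal N\to(0,1]$ and a function $\Phi:2^{\mathcal N}\to\mathbb R_{>0}$ with $\Phi(\varnothing)=1$ such that the following hold. Here $s(S)=\sum_{u\in S}s(u)$.

- **(P1)** $\Phi(S)\le\Phi(S+u)\le e^{\gamma s(u)}\Phi(S)$ for all $S$ and $u$.
- **(P2)** $\sum_{u\in O}\Phi(u\mid S)\le L\,\Phi(S)$ for all $S$ and all feasible $O$.
- **(P3)** Every set $S$ with $\Phi(S)\le e^{\gamma B}/m$ is feasible.
- **(P4)** Every feasible set $S$ has $s(S)\le mB$.

For the constraint $|S|\le k$, take $m=1$, $B=k$, $s\equiv1$ and $\Phi(S)=e^{\gamma|S|}$. The following lemma is proved in Section 3.5.

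**Lemma 3.2.** *Every constraint covered by Theorem 1.3 has a potential that can be evaluated in polynomial time on sets of elements that have arrived.*

### 3.2 Intuition and Techniques

The main algorithm of [BFS15] has two stages. A short randomized greedy stage gives up a small fraction of the optimum and bounds the total marginal value of every feasible set. Continuous greedy [CCPV11] then does the real work, at a cost governed by that bound. The same paper shows that, under a cardinality constraint, a greedy step needs to inspect only a random sample of roughly $n/k$ elements. A random order supplies such samples one after another, but an online algorithm faces three obstacles.

**The samples are not fresh.** A rejected element of $OPT$ never returns. We therefore make the state of the algorithm depend, after the sample, only on the time and on the history of acceptances. At any time, an element $u$ has either been accepted or has left no trace. In the first case its marginal is zero. In the second case the algorithm is in the very state in which $u$ would find it by arriving now. So the algorithm gains, in expectation, as if all of $OPT\setminus X$ were still to come. Related observations about unselected elements are used in [BENW15, ASS19, LRVZ21].

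**The best element of a sample is not recognizable on arrival.** Instead, we post a price that rises with every acceptance and decays with time. We split the value collected into payments and surplus, as in [FGL15, EHKS18]. High prices reduce the surplus obtained from $OPT$, but prices are high only after payments have been made. The decay rate $L$ makes these two effects cancel. Exponential prices of this kind are standard for online linear and convex programs [AD15, GM16].

**The prices need a scale.** If the initial price is too low by a factor of $c$, about $(\ln c)/\gamma$ units of capacity are wasted while it catches up. Singleton values do not reveal the scale when sizes vary. Their maximum can be about $n$ times smaller than $f(OPT)$, and their sum over a feasible set can be about $n$ times larger.

Here we adapt the first stage of [BFS15]. A short greedy run on the random sample produces a set $G$. Apart from a few exceptional elements, every feasible set has total marginal value at most $mB\cdot f(G)$ with respect to $G$. Unlike in [BFS15], the set $G$ cannot join the solution, because its elements have already been rejected. We use it only to certify that $f(G)$ is a good scale.

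### 3.3 Main Algorithm

The next lemma summarizes the greedy stage. It is proved in Section 3.4.

**Lemma 3.3.** *The sample $X$ determines a number $W$, computable in polynomial time from $X$, and a set $E\subseteq\mathcal N\setminus X$ such that:*

1. *$0\le W\le2f(OPT)$.*
2. *$f(A)\le W\cdot(1+s(A))$ for every $A\subseteq\mathcal N\setminus(X\cup E)$.*
3. *$\mathbb E[s(E)]\le4/\gamma$.*

We call the elements of $E$ *exceptional* and those of $\mathcal N\setminus(X\cup E)$ *ordinary*. The set $E$ is used only in the analysis.

The *price* of $u$ at time $t$, given a current solution $S$, is
$$\pi_t(u\mid S)=\frac WB\,e^{-Lt}\,\Phi(u\mid S).$$
We say that $u$ is *eligible* for $(S,t)$ if $S+u$ is feasible and $f(u\mid S)>\pi_t(u\mid S)$. We denote by $S_t$ the set accepted by time $t$.

> **Algorithm 1: Decaying Prices**
>
> 1. Reject the sample $X$, and compute $W$ as in Lemma 3.3. Let $S\leftarrow\varnothing$.
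> 2. When an element $u\notin X$ arrives at time $t$, reject it if it is not eligible for $(S,t)$. Otherwise, add it to $S$ with probability $q_u(t)$, where:
>    - if $f$ is monotone, $q_u(t)=1$;
>    - otherwise, $q_u(t)=e^{-x_u(t)}$, and $x_u(t)$ is the measure of the set of times $t'<t$ at which $u$ was eligible for $(S_{t'},t')$.
> 3. Return $S$.

**Remark.** The damping in the non-monotone case imitates the measured continuous greedy of [FNS11b]. The number $x_u(t)$ can be computed when $u$ arrives. Between two consecutive acceptances the solution is fixed and the price only decays, so the eligible times form an interval that one value query determines.

The output is feasible by construction. Prices are non-negative, so $f(S_t)$ never decreases.

Until the proof of Corollary 3.8, we fix $X$ and condition all probabilities on it. Define
$$O=OPT\setminus X,\qquad \tau=1-4\gamma-\frac{s(E)}B .$$
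We first show that the feasibility test has no effect up to time $\tau$.

**Lemma 3.4.** *In every execution, $S_t+u$ is feasible for all $0\le t\le\tau$ and all $u\in\mathcal N$.*

*Proof.* Let $Y_t=e^{-Lt}\Phi(S_t)$. It starts at $1$ and decreases between acceptances. By (P1), accepting an exceptional element $v$ multiplies it by at most $e^{\gamma s(v)}$.

Suppose $W>0$. Accepting an ordinary element $v$ into the current solution $S$ increases $Y$ by $B/W$ times the price of $v$. This is less than $(B/W)f(v\mid S)$. Let $A$ be the set of accepted ordinary elements. By submodularity, their marginals at acceptance add up to at most $f(A)-f(\varnothing)$. Since $A$ is feasible, Lemma 3.3 and (P4) give $f(A)\le W(1+mB)$. Hence the increases due to ordinary elements add up to at most $B(1+mB)$.

If $W=0$, then Lemma 3.3 gives $f(\{v\})=0$ for every ordinary $v$. Such an element never has a positive marginal, so it is never accepted. In both cases,
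$$Y_t\le\bigl(1+B(1+mB)\bigr)e^{\gamma s(E)}\le2mB^2e^{\gamma s(E)} .$$
Using (P1) and (1), for $0\le t\le\tau$ we get
$$\begin{aligned}
\ln\bigl(m\,\Phi(S_t+u)\bigr)&\le\ln(2m^2B^2)+\gamma+\gamma s(E)+Lt\\
&\le3\gamma^2B+\gamma s(E)+\gamma B(t+\gamma)\le\gamma B .
\end{aligned}$$
The lemma follows from (P3). ∎

The *surplus* $\sigma_t(u\mid S)$ is defined to be $f(u\mid S)-\pi_t(u\mid S)$ if $u$ is eligible for $(S,t)$, and $0$ otherwise. It is non-negative, and it vanishes when $u\in S$. Let $U_t$ and $P_t$ be the total surplus and the total price of the elements of $S_t$, each evaluated at its acceptance. Then
$$f(S_t)=f(\varnothing)+U_t+P_t. \tag{2}$$

The next lemma deals with the first obstacle of Section 3.2. Its sum ranges over all elements outside the sample, including those that have already been rejected.

**Lemma 3.5.** *The function $t\mapsto\mathbb E[U_t]$ is absolutely continuous, and for almost every $t\in[0,1]$,*
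$$\frac{d}{dt}\mathbb E[U_t]\ge\sum_{u\notin X}\mathbb E[\sigma_t(u\mid S_t)] .$$
*In the non-monotone version, moreover, $\Pr[u\in S_t]\le1-e^{-t}$ for all $u$ and $t$.*

*Proof.* Give every element its own independent random number for the coin toss in Step 2. Fix $u\notin X$, and let $\mathcal F_u$ consist of the arrival times and coins of all the other elements. Let $S^u_t$ be the solution at time $t$ of the execution in which $u$ is skipped. This trajectory is determined by $\mathcal F_u$, so it is independent of $T_u$.

The decision on an element depends only on that element, its time, its coin and the past trajectory of the solution. Therefore the real execution agrees with $S^u$ for as long as $u$ has not been accepted. In particular, they agree before time $T_u$. We may thus compute $x_u(t)$ and $q_u(t)$ along $S^u$, for all $t$, without changing the decision on $u$. Both are then determined by $\mathcal F_u$.

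Integrating over $T_u$ and summing over $u$ gives
$$\mathbb E[U_t]=\int_0^t\sum_{u\notin X}\mathbb E\bigl[q_u(z)\,\sigma_z(u\mid S^u_z)\bigr]\,dz. \tag{3}$$
On the other hand, $\sigma_t(u\mid S_t)$ equals $0$ if $u\in S_t$, and equals $\sigma_t(u\mid S^u_t)$ otherwise. Hence
$$\mathbb E[\sigma_t(u\mid S_t)]=\mathbb E\bigl[\Pr[u\notin S_t\mid\mathcal F_u]\cdot\sigma_t(u\mid S^u_t)\bigr]. \tag{4}$$

By (3) and (4), it suffices to show that $\Pr[u\notin S_t\mid\mathcal F_u]\le q_u(t)$. This is trivial in the monotone version. In the other version, $x_u'(z)$ is almost everywhere the indicator that $u$ is eligible for $(S^u_z,z)$. Thus
$$\Pr[u\in S_t\mid\mathcal F_u]=\int_0^tx_u'(z)\,e^{-x_u(z)}\,dz=1-e^{-x_u(t)}=1-q_u(t).$$
Since $x_u(t)\le t$, this also proves the last claim. ∎

Let $c(t)=1$ in the monotone case and $c(t)=e^{-t}$ otherwise.

**Corollary 3.6.** *For every $t\in[0,1]$, $\mathbb E[f(O\cup S_t)]\ge c(t)f(O)$.*

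*Proof.* The monotone case is immediate. In the other case, apply Lemma 2.2 to the function $R\mapsto f(O\cup R)$, using the last claim of Lemma 3.5. ∎

We now balance the surplus against the payments.

**Lemma 3.7.** *$\mathbb E[f(S_1)]\ge\rho\,\tau f(O)-\frac\gamma2f(OPT)$.*

*Proof.* Assume $\tau>0$, as otherwise there is nothing to prove. Let
$$Z_t=\frac WB\,e^{-Lt}\,\Phi(S_t).$$
At every acceptance, $Z_t$ jumps by exactly the price of the accepted element. Between acceptances its derivative is $-LZ_t$. Therefore
$$P_t=Z_t-Z_0+L\int_0^tZ_z\,dz. \tag{5}$$
Define $g(t)=\mathbb E[f(S_t)-Z_t]$. By (2) and (5),
$$g(t)=f(\varnothing)-Z_0+\mathbb E[U_t]+L\int_0^t\mathbb E[Z_z]\,dz. \tag{6}$$
In particular, $g$ is absolutely continuous and $g(0)\ge-Z_0$.

Let $t\le\tau$. By Lemma 3.4, $\sigma_t(u\mid S_t)\ge f(u\mid S_t)-\pi_t(u\mid S_t)$ for every $u$. Since $O$ is feasible, submodularity and (P2) give
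$$\sum_{u\notin X}\sigma_t(u\mid S_t)\ge\sum_{u\in O}\bigl[f(u\mid S_t)-\pi_t(u\mid S_t)\bigr]\ge f(O\cup S_t)-f(S_t)-LZ_t .$$
Differentiate (6), and apply Lemma 3.5 and Corollary 3.6. The two terms $L\,\mathbb E[Z_t]$ cancel, so for almost every $t\le\tau$,
$$g'(t)\ge c(t)f(O)-\mathbb E[f(S_t)]=c(t)f(O)-g(t)-\mathbb E[Z_t].$$
Multiplying by $e^t$ and integrating yields
$$g(\tau)\ge h(\tau)f(O)-Z_0-\int_0^\tau\mathbb E[Z_t]\,dt,\qquad\text{where } h(\tau)=e^{-\tau}\int_0^\tau e^tc(t)\,dt. \tag{7}$$
Here $h(\tau)=1-e^{-\tau}$ in the monotone case and $h(\tau)=\tau e^{-\tau}$ otherwise. Both functions are concave on $[0,1]$, with $h(0)=0$ and $h(1)=\rho$. So $h(\tau)\ge\rho\tau$.

It remains to bound the error terms in (7). By (2) and feasibility, $P_\tau\le f(OPT)$. By Lemma 3.3, $Z_0\le2f(OPT)/B$. Thus (5) gives
$$L\int_0^\tau Z_t\,dt\le P_\tau+Z_0\le2f(OPT).$$
Using (1),
$$Z_0+\int_0^\tau\mathbb E[Z_t]\,dt\le\Bigl(\frac2B+\frac2{\gamma B}\Bigr)f(OPT)\le\frac{2\gamma(1+\gamma)}5f(OPT)\le\frac\gamma2f(OPT).$$
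The lemma follows since $\mathbb E[f(S_1)]\ge\mathbb E[f(S_\tau)]\ge g(\tau)$. ∎

**Corollary 3.8.** *Algorithm 1 is $(\rho-5\gamma)$-competitive.*

*Proof.* We now average over $X$. Since $f(O)\le f(OPT)$,
$$\tau f(O)\ge f(O)-\Bigl(4\gamma+\frac{s(E)}B\Bigr)f(OPT).$$
Lemma 2.1 gives $\mathbb E[f(O)]\ge(1-\gamma)f(OPT)$. Lemma 3.3 and (1) give $\mathbb E[s(E)]/B\le4/(\gamma B)\le\gamma$. Hence $\mathbb E[\tau f(O)]\ge(1-6\gamma)f(OPT)$. By Lemma 3.7, the competitive ratio is at least $\rho(1-6\gamma)-\gamma/2$. This is at least $\rho-5\gamma$ because $\rho<2/3$. ∎

Given Lemmata 3.2 and 3.3, this proves Theorem 1.3.

### 3.4 The greedy stage

In this section we prove Lemma 3.3. We run the greedy algorithm twice and obtain two disjoint sets. The second run is a device of [GRST10] for non-monotone objectives.

Ties are broken by a fixed total order on $\mathcal N$. If the input does not provide one, we give the elements independent random tags and condition the whole analysis on them.

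> **Algorithm 2: Greedy Scale$(X)$**
>
> 1. Let $C\leftarrow X$.
> 2. For $i=1,2$:
>    - Let $G_i\leftarrow\varnothing$.
>    - While $s(G_i)<1$ and some $v\in C$ has $f(v\mid G_i)>0$, move from $C$ to $G_i$ the element maximizing $f(v\mid G_i)/s(v)$.
> 3. Return $W=f(G_1)+f(G_2)$.

Let $G(X)=G_1\cup G_2$, and define
$$E=\{u\notin X: u\in G(X+u)\}.$$
The three parts of Lemma 3.3 are the next three statements.

**Observation 3.9.** *$W\le2f(OPT)$.*

*Proof.* Each $G_i$ has size less than $2$, so $\Phi(G_i)\le e^{2\gamma}$ by (P1). Also $\ln m\le\gamma^2B\le\gamma(B-2)$. Hence each $G_i$ is feasible by (P3). ∎

**Lemma 3.10.** *Every set $A$ of ordinary elements has $f(A)\le W\cdot(1+s(A))$.*

*Proof.* Let $u$ be ordinary. On input $X+u$, Algorithm 2 never selects $u$. It therefore makes the same selections as on input $X$, with $u$ available at every step. We claim that for $i=1,2$,
$$f(u\mid G_i)\le s(u)\,f(G_i). \tag{8}$$

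This is clear if $f(u\mid G_i)\le0$. Otherwise, the $i$-th run must have stopped because $s(G_i)\ge1$. By the greedy rule and submodularity, every element selected in this run had a ratio of marginal value to size at least $f(u\mid G_i)/s(u)$. Summing over these elements,
$$f(G_i)\ge f(G_i)-f(\varnothing)\ge s(G_i)\,\frac{f(u\mid G_i)}{s(u)}\ge\frac{f(u\mid G_i)}{s(u)} ,$$
which proves (8).

By (8) and submodularity, $f(A\cup G_i)\le f(G_i)(1+s(A))$. Since $G_1$ and $G_2$ are disjoint, the sets $A\cup G_1$ and $A\cup G_2$ intersect in $A$. Submodularity and non-negativity now give
$$f(A)\le f(A\cup G_1)+f(A\cup G_2)\le W\cdot(1+s(A)).\qquad∎$$

The last part is a weighted form of the sampling lemma of Gärtner and Welzl [GW01].

**Lemma 3.11.** *$\mathbb E[s(E)]\le4/\gamma$.*

*Proof.* The event $u\in G(X+u)$ depends only on $X\setminus\{u\}$. Let $p_u$ be its probability. Then $\Pr[u\in E]=(1-\gamma)p_u$ and $\Pr[u\in G(X)]=\gamma p_u$. Hence
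$$\mathbb E[s(E)]=\frac{1-\gamma}\gamma\,\mathbb E[s(G(X))]\le\frac4\gamma .\qquad∎$$

*Proof of Theorem 1.1.* Apply Corollary 3.8 with $m=1$, $B=k$, $s\equiv1$ and $\Phi(S)=e^{\gamma|S|}$. Each $G_i$ then has at most one element, so $W$ is determined by $f(\varnothing)$ and the singleton values of the sample. Every later element $u$ requires only the query $f(S+u)$. ∎

### 3.5 Packing Constraints and Matroid Unions

In this section we prove Lemma 3.2. We keep $\gamma$ and $L$ fixed, and say that a potential has *dimension* $m'$ if it satisfies Definition 3.1 with $m'$ in place of $m$.

**Observation 3.12.** *A packing constraint of capacity $B$ with $m'$ rows has a potential of dimension $m'$.*

*Proof.* Let $s(u)=\max_ia_{iu}$ and
$$\Phi(S)=\frac1{m'}\sum_{i=1}^{m'}\exp\Bigl(\gamma\sum_{u\in S}a_{iu}\Bigr).$$
Properties (P1), (P3) and (P4) are immediate. Property (P2) follows row by row from the inequality $e^{\gamma a}-1\le a(e^\gamma-1)$, which holds for $a\in[0,1]$. ∎

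For a matroid, the row loads are replaced by the levels of a chain of dense sets. Similar "water levels" are used for online assignment by Hathcock et al. [HJP+24].

**Lemma 3.13.** *The $B$-fold union of a loopless matroid $\mathcal M$ of rank $m'$ has a potential of dimension $m'$.*

*Proof.* Let $r$ be the rank function of $\mathcal M$. Let $r_j$ be the rank function of its $j$-fold union, with $r_0\equiv0$. By the matroid union theorem and algorithm [Sch03, Chapter 42], $r_j(S)$ can be computed in polynomial time from independence queries on subsets of $S$, and
$$r_j(S)=\min_{F\subseteq\mathcal N}\psi_j(F),\qquad\text{where }\psi_j(F)=|S\setminus F|+j\,r(F). \tag{9}$$
For $j\ge1$, let $d_j(S)=r_j(S)-r_{j-1}(S)$. These are non-negative integers that vanish for $j>|S|$. They are non-increasing in $j$, because (9) is a minimum of affine functions of $j$. Set $s\equiv1$, $w_j=e^{\gamma j}-e^{\gamma(j-1)}$ and
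$$\Phi(S)=1+\frac1{m'}\sum_{j\ge1}w_j\,d_j(S).$$

Property (P4) is clear. If $S$ is infeasible, then $r_B(S)<|S|$, so $d_j(S)\ge1$ for all $j\le B+1$. Hence $\Phi(S)\ge e^{\gamma(B+1)}/m'$, which proves (P3).

For the other two properties, fix $S$. The function $\psi_j$ is submodular, so it has a unique maximal minimizer $F_j$. We have $F_0=\mathcal N$, and $F_j=\varnothing$ for $j>|S|$. Submodularity of $\psi_j$ and monotonicity of $r$ give
$$\psi_j(F_j\cup F_{j+1})+\psi_{j+1}(F_j\cap F_{j+1})\le\psi_j(F_j)+\psi_{j+1}(F_{j+1}).$$
So $F_j\cup F_{j+1}$ minimizes $\psi_j$, and thus $F_{j+1}\subseteq F_j$. Moreover, for $j\ge1$ we have $r_{j-1}(S)\le\psi_{j-1}(F_j)=r_j(S)-r(F_j)$, that is,
$$r(F_j)\le d_j(S). \tag{10}$$

Let $u\notin S$, and let $\ell$ be the largest index with $u\in F_\ell$. By (9), $r_j(S+u)=r_j(S)$ for $j\le\ell$, and $r_j(S+u)=r_j(S)+1$ for $j>\ell$. So adding $u$ increases $d_{\ell+1}$ by one and changes no other $d_j$. Therefore
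$$\Phi(u\mid S)=\frac{w_{\ell+1}}{m'}=\frac{e^\gamma-1}{m'}\Bigl(1+\sum_{j\ge1:\,u\in F_j}w_j\Bigr).$$
Let $I$ be independent in $\mathcal M$. Then $|I|\le m'$, and $|I\cap F_j|\le d_j(S)$ by (10). Hence
$$\sum_{u\in I}\Phi(u\mid S)\le\frac{e^\gamma-1}{m'}\Bigl(m'+\sum_{j\ge1}w_j\,d_j(S)\Bigr)=(e^\gamma-1)\,\Phi(S).$$
Taking $I=\{u\}$ gives (P1). Summing over the $B$ independent parts of a feasible set gives (P2). ∎

*Proof of Lemma 3.2.* Let the constraints being intersected have potentials $(s_a,\Phi_a)$ of dimensions $m_a$, where $\sum_am_a=m$. Define
$$s(u)=\max_as_a(u),\qquad\Phi=\frac1m\sum_am_a\Phi_a .$$
Properties (P1) and (P2) are preserved by averaging. If $S$ violates constraint $a$, then $m\Phi(S)\ge m_a\Phi_a(S)>e^{\gamma B}$, which gives (P3). Finally, a feasible set $S$ has $s(S)\le\sum_as_a(S)\le mB$, which is (P4). ∎

## 4 A Matching Upper Bound

In this section we prove Theorem 1.2. We use the product set system familiar from the hardness of maximum coverage [Fei98]. Sets of one color are disjoint, while sets of different colors overlap independently. Colors repeat so rarely that an online algorithm almost never accepts two sets of one color. Yet there are so many colors that one of them contains a perfect cover.

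Fix $\xi\in(0,1)$. Let $Q$ be a large integer, and let $n=\lfloor\xi Q/k\rfloor$. Give each element an independent uniform *label* $(c,z)\in[Q]\times[k]$, and call $c$ its *color*. An element labeled $(c,z)$ covers the points $y\in[k]^Q$ with $y_c=z$. Let $f(S)$ be the fraction of $[k]^Q$ covered by $S$.

**Lemma 4.1.** *If $Q$ is large enough, then $\mathbb E[f(OPT)]\ge1-\xi$.*

*Proof.* Call a color *complete* if all $k$ of its labels occur. If some color is complete, then $f(OPT)=1$.

As $Q\to\infty$, the numbers of occurrences of any fixed collection of labels converge jointly to independent Poisson variables of mean $\xi/k^2$. Let $p=(1-e^{-\xi/k^2})^k>0$. A given color is complete with probability $p+o(1)$, and two given colors are both complete with probability $p^2+o(1)$. So the number $K$ of complete colors satisfies
$$\Pr[K>0]\ge\frac{\mathbb E[K]^2}{\mathbb E[K^2]}\ge\frac{Q^2(p+o(1))^2}{Q+Q^2(p^2+o(1))}\longrightarrow1.\qquad∎$$

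**Lemma 4.2.** *The output $S$ of any online algorithm has $\mathbb E[f(S)]\le1-(1-1/k)^k+\xi$.*

*Proof.* We may reveal each label to the algorithm on arrival, since the labels seen so far determine the answers to all permitted queries. Condition on the history up to the $j$-th acceptance, if it occurs. The labels of the later elements are still independent and uniform. So the probability that any later element has the color just accepted is at most $n/Q\le\xi/k$.

By a union bound over the at most $k$ acceptances, the accepted elements have distinct colors with probability at least $1-\xi$. In that case
$$f(S)=1-(1-1/k)^{|S|}\le1-(1-1/k)^k.$$
In the remaining case $f(S)\le1$. ∎

A $\beta$-competitive algorithm meets its guarantee for every fixed labeling, and hence also on average over labelings. The two lemmata give $\beta(1-\xi)\le1-(1-1/k)^k+\xi$. Letting $\xi\to0$ proves Theorem 1.2.

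## 5 Conclusion

The optimal competitive ratio of the monotone submodular secretary problem tends to $1-1/e$, and a posted price algorithm attains this limit.

Three questions are left open. We do not know the exact rate of convergence in $k$. We do not know whether $1/e$ is the right limit for non-monotone objectives. Finally, it would be interesting to replace $m$ in Theorem 1.3 by the column sparsity, as is possible for linear objectives [KRTV14].
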